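\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Smooth density of states and Lyapunov exponents \\
for weakly coupled strongly mixing potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\EE}{{\bf E}}
\newcommand{\uu}{{\bf u}}
\newcommand{\sv}{{\bf s}}
\newcommand{\one}{{\bf 1}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Bb}{{\cal B}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Ff}{{\cal F}}
\newcommand{\Kk}{{\cal K}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Qq}{{\cal Q}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Uu}{{\cal U}}
\newcommand{\Ww}{{\cal W}}
\newcommand{\osc}{\mathop{\rm osc}\nolimits}
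\newcommand{\Ent}{{\rm Ent}}

\begin{document}

\maketitle

\begin{abstract}
We consider discrete Schr\"odinger operators whose potential is sampled by a
smooth function along the doubling map or a cat map. For every $r$ and every
sufficiently small coupling constant, the integrated density of states and the
Lyapunov exponent are shown to be of class $C^r$. Unless the sampling function
is a coboundary, this holds on the whole real line, band center and band edges
included. The same regularity is proved, with no arithmetic condition on the
coupling constant, for the Anderson-Bernoulli model on $\ZZ$ with a small
non-zero second neighbor hopping, and for the Anderson-Bernoulli ladder at
energies with one open channel.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\Sigma^\ZZ$ be a subshift over a finite alphabet, $S$ the left
shift and $\PP$ a mixing invariant probability measure. A continuous real
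function $V$ on $\Omega$ and a coupling constant $\lambda>0$ define the operators
\begin{equation}
\label{eq-H}
(H_{\lambda,\omega}\psi)_n\;=\;\psi_{n+1}+\psi_{n-1}+\lambda\,V(S^n\omega)\,\psi_n
\end{equation}
on $\ell^2(\ZZ)$. Their Lyapunov exponent $\gamma_\lambda$ and integrated density
of states $N_\lambda$ are linked by the Thouless formula
\begin{equation}
\label{eq-Thouless}
\gamma_\lambda(E)\;=\;\int\log|E-E'|\;dN_\lambda(E')\;.
\end{equation}
When $\Omega$ codes a hyperbolic map, Chulaevsky and Spencer \cite{CS} computed
$\gamma_\lambda$ to leading order in $\lambda$ inside the band. Sadel and
Schulz-Baldes \cite{SS} treated the band center and the band edges, where
$\gamma_\lambda$ varies on the energy scales $\lambda^2$ and $\lambda^{4/3}$.
Anderson localization at small coupling was proved by Bourgain and Schlag
\cite{BS} away from these energies, and by Avila, Damanik and Zhang
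\cite{ADZ1,ADZ2} on the whole spectrum. Much less is known about the dependence
of $\gamma_\lambda$ and $N_\lambda$ on $E$ at fixed $\lambda$. H\"older continuity
has been obtained in various regimes \cite{BS,DKP,PWP}. We know of no stronger
result in the literature on these models, not even that $dN_\lambda$ has a
density.

\vspace{.2cm}

The difficulty is that a symbolic dynamics offers only finitely many choices at
each step. One therefore cannot average over a single potential value as in
\cite{Weg,ST}. The same difficulty is well known from the Anderson-Bernoulli
model. There $dN_\lambda$ has a singular component at large coupling \cite{CKM},
while in the bulk the H\"older exponent tends to $1$ as $\lambda\to0$
\cite{Bo1,HV}. Bourgain \cite{Bo2} proved that $N_\lambda$ is $C^r$ inside the
band for certain small {\em algebraic} $\lambda$. The arithmetic hypothesis
enters through a spectral gap theorem for matrices with algebraic entries.

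\vspace{.2cm}

Here we prove $C^r$ regularity for {\em every} small coupling constant. We do so
for the two standard examples of \cite{CS,BS,SS}, and also for two models with
independent Bernoulli potentials. The role of arithmetic is taken over by the
exponentially small dependence of the transfer matrices on distant symbols. It
produces holonomy loops of every small size, and these destroy high frequencies
on the projective line. In the Bernoulli models such a dependence is generated
by an evanescent channel.

\vspace{.2cm}

Several ideas are borrowed. That a contraction of high frequencies yields
smoothness of $N_\lambda$ is the strategy of \cite{ST,Bo2}. Drawing such a
contraction from the non-integrability of the stable and unstable foliations goes
back to Dolgopyat \cite{Dol}. For circle maps our argument is close to the
transversality method of Tsujii \cite{Tsu}, see also \cite{AGT,CL}. For cat maps
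we use the roughness of the invariant bundles, as do Tsujii and Zhang \cite{TZ}
for Anosov flows, and the obstruction to their smoothness is an analogue of the
Anosov cocycle \cite{HK}. Further sources are named where they are used.
Section~\ref{sec-results} states the results. Sections~\ref{sec-transfer} and
\ref{sec-osc} contain the general arguments, and the remaining sections apply
them.

\section{Set-up and results}
\label{sec-results}

Let $T$ be either the map $\theta\mapsto d\,\theta$ of $\RR/\ZZ$ with an integer
$d\geq2$, or a cat map, namely a matrix in ${\rm SL}(2,\ZZ)$ of trace larger than
$2$ acting on $\RR^2/\ZZ^2$. The invariant measure is the Lebesgue measure. Let
$f$ be a real, non-constant $C^\infty$ function of mean zero, and take
$f(T^n\theta)$ as potential in \eqref{eq-H}. For the circle map one passes to the
natural extension, or works on the half line; $\gamma_\lambda$ and $N_\lambda$ are
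the same. Since correlations decay exponentially, the spectral density
$$
D_f(k)\;=\;\lim_{n\to\infty}\frac1n\int d\theta\;
\Bigl|\sum_{j=0}^{n-1}e^{\imath kj}f(T^j\theta)\Bigr|^2
$$
is real analytic. It is even and not identically zero, and $D_f(0)=0$ holds only
for coboundaries. We define a finite set of exceptional energies by
$$
\Ee_f=\emptyset\quad\mbox{if }D_f(0)>0\;,\qquad
\Ee_f=\{0,\pm2\}\cup\{2\cos k\,|\,D_f(2k)=0\}\quad\mbox{otherwise.}
$$

\begin{theo}
\label{theo-hyp}
Let $r\in\NN$ and let $I$ be a closed interval disjoint from $\Ee_f$. There is
$\lambda_0>0$ such that $N_\lambda$ and $\gamma_\lambda$ are of class $C^r$ on $I$
for all $0<\lambda<\lambda_0$. In particular, one can take $I=\RR$ if $D_f(0)>0$.
\end{theo}

In the second result the potential values are independent and identically
distributed. They take finitely many values, and at least two. The {\em chain} is
the operator on $\ell^2(\ZZ)$ given by
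$$
(H\psi)_n\;=\;\psi_{n+1}+\psi_{n-1}+\tau\,(\psi_{n+2}+\psi_{n-2})+\lambda V_n\psi_n\;,
\qquad 0<|\tau|<\tfrac14\;.
$$
The {\em ladder} is the usual Anderson model on the strip $\ZZ\times\{+,-\}$,
$$
(H\psi)_{n,\pm}\;=\;\psi_{n+1,\pm}+\psi_{n-1,\pm}+\psi_{n,\mp}
+\lambda V_{n,\pm}\psi_{n,\pm}\;,
$$
which has spectrum $[-3,3]$ for $\lambda=0$.

\begin{theo}
\label{theo-Bernoulli}
Let $r\in\NN$. For the chain let $I=\RR$, and for the ladder let $I$ be a closed
interval disjoint from $[-1,1]$. There is $\lambda_0>0$ such that $N_\lambda$ and
the Lyapunov exponents are of class $C^r$ on $I$ for all $0<\lambda<\lambda_0$.
\end{theo}

Both theorems follow from one criterion. Let $\Omega$ be a mixing subshift of
finite type and $\PP$ a Markov measure of full support. Write $\omega=(a,t)$, with
past $a=(\omega_n)_{n<0}$ and future $t=(\omega_n)_{n\geq0}$. Given $\omega_0=i$,
past and future are independent, with laws $\mu_i$ and $\nu_i$. The future of
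$S^{-n}\omega$ is denoted by $a_nt$. For a function $u$ of the future with values
in a normed space, let $\osc_m(u)$ be the supremum of $\|u(t)-u(t')\|$ over
futures sharing their first $m$ symbols. The $\beta$-H\"older norm of $u$ is
$\sup\|u\|+\sup_{m\geq1}e^{\beta m}\osc_m(u)$.

Let $B(t)=B^E(t)\in{\rm SL}(2,\RR)$ depend on a parameter $E$ in a compact interval
$J$, and set $B_n(t)=B(S^{n-1}t)\cdots B(t)$. We suppose:

\vspace{.2cm}

\noindent {\bf (H1)} $E\mapsto B^E$ is a $C^\infty$ map into the $\beta$-H\"older
functions.

\vspace{.1cm}

\noindent {\bf (H2)} $\|B^E_n(t)\|\leq Ce^{\epsilon n}$ for all $E,t,n$, where
$\epsilon\leq\beta/4$.

\vspace{.2cm}

\noindent If $t,t'$ share $m\geq1$ symbols, put
$G^n_a(t,t')=B_n(a_nt)B_n(a_nt')^{-1}$. Consecutive terms of this sequence differ
by at most $Ce^{2\epsilon n-\beta(n+m)}$. It therefore has a continuous limit
$G_a(t,t')$, the unstable holonomy of \cite{BGV}, and
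\begin{equation}
\label{eq-hol}
\|G^n_a(t,t')-\one\|\leq Ce^{-\beta m}\;,\qquad
\|G^n_a(t,t')-G_a(t,t')\|\leq Ce^{-\beta n/2}\;.
\end{equation}
Fix a future $t^i$ for each first symbol $i$, and set $G(a,t)=G_a(t,t^i)$. A matrix
$g$ acts on the circle $S^1_\pi=\RR/\pi\ZZ$ through the directions of the vectors
$e_x=(\cos x,\sin x)$. Let $g_*$ be the push-forward of densities and $H^s$ the
Sobolev space on $S^1_\pi$. The last hypothesis says that averaging the holonomy
over the past gains $\kappa\in(0,1]$ derivatives:

\vspace{.2cm}

\noindent {\bf (H3)} For each $i$, the operator
$(\Uu v)(t)=\int d\mu_i(a)\,G(a,t)_*v(a)$ is bounded from $L^2(\mu_i;H^0)$ to
$L^2(\nu_i;H^\kappa)$, uniformly in $E$.

\begin{theo}
\label{theo-crit}
There is $\epsilon>0$, depending only on $\PP$, $\beta$, $\kappa$ and $r$, such
that {\rm (H1)}, {\rm (H2)} and {\rm (H3)} imply that
$\gamma(E)=\lim\frac1n\,\EE\log\|B^E_n\|$ is of class $C^r$ on $J$.
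\end{theo}

\begin{rem} {\rm
Already $r=1$ gives a continuous density of states and the Wegner estimate
$|N_\lambda(E)-N_\lambda(E')|\leq C_\lambda|E-E'|$ on $I$. Positivity of the
Lyapunov exponent is not assumed anywhere.
}\end{rem}

\begin{rem} {\rm
The threshold $\lambda_0$ depends on $r$, and the $C^r$ bounds are not uniform in
$\lambda$. For the chain $\lambda_0$ also depends on $\tau$. The case $\tau=0$ is
not covered: there the holonomy is trivial and (H3) fails.
}\end{rem}

\section{From smoothing holonomies to smooth exponents}
\label{sec-transfer}

This section proves Theorem~\ref{theo-crit}. Constants are uniform in $E\in J$.
The transfer operator $\Ll=\Ll_E$ of the projective dynamics acts on functions
$u(t,x)$, and its powers are
$$
(\Ll^nu)(t)\;=\;\int d\mu_i(a)\;B_n(a_nt)_*\,u(a_nt)\;,
$$
where $i$ is the first symbol of $t$. It is positive and preserves the integral
over $(t,x)$, so it contracts the corresponding $L^1$-norm $\|u\|_1$. Let
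$|u|_{\alpha,s}$ be the $\alpha$-H\"older norm of $t\mapsto u(t)\in H^s$. For dyadic
$K$, let $P_K$ project on the frequencies $K\leq|\xi|<2K$ in $x$, the frequency $0$
being included in $P_1$. We use two elementary facts. The norm of $g_*$ on $H^s$ is
at most $C\|g\|^{m_s}$, with $m_s$ depending only on $s\in\RR$. On bounded sets,
$g\mapsto g_*$ is Lipschitz as a map into the operators $H^{s+1}\to H^s$, and also
into the operators $L^1\to H^{-2}$.

\begin{lemma}
\label{lem-reg}
Let $0<\alpha\leq\beta$ and $s\geq0$. There are $\tilde s$ and $\epsilon_0>0$,
depending only on $\PP,\alpha,s,\kappa$, such that for $\epsilon\leq\epsilon_0$ and
some $c>0$
$$
|\Ll^nu|_{\alpha/2,s}\;\leq\;C\,\bigl(\|u\|_1+e^{-cn}|u|_{\alpha,\tilde s}\bigr)\;.
$$
\end{lemma}

\noindent {\bf Proof.} We take $\tilde s=\sigma+1$, with $\sigma$ fixed at the end.
Set $u_n=\Ll^nu$ and $D_n=\|u\|_1+e^{-cn}|u|_{\alpha,\sigma+1}$, where
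$0<c\leq\alpha$.

We begin with a weak bound. Replacing $t$ by a future $t'$ with the same first
symbol changes $\|u(a_nt)\|_{L^1(S^1_\pi)}$ by at most
$Ce^{-\alpha n}|u|_{\alpha,0}$. Averaging over $t'$ gives
$\int d\mu_i(a)\|u(a_nt)\|_{L^1(S^1_\pi)}\leq CD_n$ for every $t$. Moreover,
$u_n(t)-u_n(t')$ is the $\mu_i$-average of
$$
B_n(a_nt)_*\bigl(u(a_nt)-u(a_nt')\bigr)
+\bigl(G^n_a(t,t')_*-1\bigr)B_n(a_nt')_*u(a_nt')\;.
$$
Push-forwards are isometries of $L^1(S^1_\pi)$, so \eqref{eq-hol} implies
\begin{equation}
\label{eq-weak}
|u_n|_{\alpha,-2}\;\leq\;C\,D_n\;.
\end{equation}

Next we bound $A_n=\|u_n\|_{L^2(H^\sigma)}$. As $G$ is bounded, $\Uu$ maps
$L^2(H^{2\sigma})$ boundedly to $L^2(H^{2\sigma})$. By interpolation with (H3), it
maps $L^2(H^\sigma)$ to $L^2(H^{\sigma+\kappa/2})$. For $1\leq l\leq n$ put
$$
\bar u(a)=\int d\nu_i(t')\,u_{n-l}(a_lt')\;,\qquad v(a)=B_l(a_lt^i)_*\bar u(a)\;.
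$$
Then $\|v\|_{L^2(H^\sigma)}\leq Ce^{m_\sigma\epsilon l}A_{n-l}$, and
$u_n(t)-\Uu v(t)$ is the $\mu_i$-average of
$$
B_l(a_lt)_*\bigl(u_{n-l}(a_lt)-\bar u(a)\bigr)
+\bigl(G^l_a(t,t^i)_*-G(a,t)_*\bigr)v(a)\;.
$$
By \eqref{eq-hol} and \eqref{eq-weak}, this has $H^{-3}$-norm at most
$Ce^{-\alpha l/4}D_{n-l}$ if $\epsilon$ is small. Hence
\begin{equation}
\label{eq-gain}
\|P_Ku_n\|_{L^2(H^\sigma)}\;\leq\;
CK^{-\kappa/2}e^{m_\sigma\epsilon l}A_{n-l}+CK^{\sigma+3}e^{-\alpha l/4}D_{n-l}\;.
\end{equation}
For $K\geq2$ let $l_K=\lceil\frac4\alpha(\sigma+4)\log K\rceil$. Choose $\epsilon_0$
and $c$ so small that
$$
\exp\bigl(((m_\sigma+m_{\sigma+1})\epsilon_0+c)\,l_K\bigr)\;\leq\;CK^{\kappa/4}\;.
$$
Let $Q=\max_{n'<n}A_{n'}/D_{n'}$. If $l_K\leq n$, then \eqref{eq-gain} with $l=l_K$
and $D_{n-l}\leq e^{cl}D_n$ give the bound $CK^{-\kappa/4}(Q+1)D_n$. If $l_K>n$, then
directly
$$
\|P_Ku_n\|_{L^2(H^\sigma)}\;\leq\;
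CK^{-1}e^{m_{\sigma+1}\epsilon n}|u|_{\alpha,\sigma+1}\;\leq\;CK^{-3/4}D_n\;.
$$
Sum these bounds over $K>K_0$ and use \eqref{eq-weak} for $K\leq K_0$. For a large
fixed $K_0$ one gets $A_n/D_n\leq Q/2+C$. Thus $A_n\leq CD_n$ by induction.

Finally, cylinders of length $m$ have measure at least $e^{-hm}$, with $h$ depending
on $\PP$. The function $w=P_Ku_n/D_n$, with values in $H^0$, therefore satisfies
$$
\osc_m(w)\leq CK^2e^{-\alpha m}\;,\qquad
\sup\|w\|\leq Ce^{hm/2}K^{-\sigma}+CK^2e^{-\alpha m}
$$
for all $m\geq1$. Taking $m=1+\lceil\frac{2s+6}{\alpha}\log K\rceil$ and
$\sigma=\sigma(h,\alpha,s)$ large gives $\sup\|w\|\leq CK^{-2s-4}$. A geometric mean
then gives $\osc_m(w)\leq CK^{-s-1}e^{-\alpha m/2}$ for all $m$. It remains to sum
over $K$. \hfill $\Box$

\vspace{.2cm}

Lemma~\ref{lem-reg} will be applied a finite number of times, depending only on $r$.
We assume $\epsilon$ small enough for all these applications.

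\begin{lemma}
\label{lem-unique}
There is a continuous probability density $\rho_E$ with
$\int dx\,\rho_E(t,x)=1$ for all $t$, such that $\Ll^nu\to\rho_E\int u$ in $L^1$ for
every $u\in L^1$.
\end{lemma}

\noindent {\bf Proof.} By Lemma~\ref{lem-reg} and approximation, the orbit of every
probability density approaches a fixed ball of the norm $|\cdot|_{\beta/2,1}$. This
ball is compact in $L^1$. For a Markov operator with such a compact attracting set,
the theorem of Lasota, Li and Yorke \cite{LLY} provides finitely many probability
densities which are permuted by the operator and whose span attracts every orbit.
Being periodic, they lie in the ball and so are continuous. Their integrals over $x$
equal $1$ because $\PP$ is mixing. It is thus enough to exclude two distinct such
densities $\rho_1,\rho_2$ fixed by some power $\Ll^q$. Below $n$ is a multiple of $q$.

Suppose $\gamma(E)>0$. Then $\|B_n\|\to\infty$ in probability, and a matrix of large
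norm maps all but a short arc into a short arc. Since $\rho_1(t)$ and $\rho_2(t)$ are
bounded and have equal mass, $\rho_1-\rho_2=\Ll^n(\rho_1-\rho_2)$ tends weakly to
zero. This is a contradiction.

If $\gamma(E)=0$ we use the entropy argument of Ledrappier \cite{Led}. With
$\Ent(\rho)=\int dx\,\rho\log\rho$, a change of variables gives
$$
\EE\,\Ent(B_{n*}\rho_j)-\EE\,\Ent(\rho_j)\;=\;
2\,\EE\int dx\;\rho_j(t,x)\log\|B_n(t)e_x\|\;.
$$
By invariance the right side is proportional to $n$, and it is $o(n)$, so it
vanishes. The left side is the defect in Jensen's inequality for the average
$\rho_j=\Ll^n\rho_j$. Strict convexity and continuity give
$B_n(a_nt)_*\rho_j(a_nt)=\rho_j(t)$ for all $(a,t)$. Since
$\|\rho_j(a_nt)-\rho_j(a_nt^i)\|_{L^1}\to0$, it follows that
$G(a,t)_*\rho_j(t^i)=\rho_j(t)$. Hence $\rho_1(t^i)\neq\rho_2(t^i)$ for some $i$, and
the matrices $G(a',t)^{-1}G(a,t)$ preserve both of these densities. Their common
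stabilizer is compact. It is not conjugate to ${\rm SO}(2)$, which preserves only one
probability density, so it is finite. By uniform continuity, $G(a,t)=G(a',t)$ for all
$t$ and all $a$ in a cylinder $\Aa$ around $a'$. But then
$\Uu(1_\Aa\,\varphi)(t)=\mu_i(\Aa)\,G(a',t)_*\varphi$ for every $\varphi\in H^0$,
which contradicts (H3). \hfill $\Box$

\begin{lemma}
\label{lem-rate}
Let $0<\alpha\leq\beta$ and $s\geq1$. There is $s'=s'(\PP,\alpha,s,\kappa)$ such that
$|\Ll^nu|_{\alpha/4,s}\leq Ce^{-c\sqrt n}\,|u|_{\alpha,s'}$ whenever $\int u=0$.
\end{lemma}

\noindent {\bf Proof.} Apply Lemma~\ref{lem-reg} with $(\alpha/2,s)$ to $\Ll^mu$, and
bound $|\Ll^mu|_{\alpha/2,\tilde s}$ by a second application. This gives $s'$ such
that
\begin{equation}
\label{eq-two}
|\Ll^{m+l}u|_{\alpha/4,s}\;\leq\;C_1\|\Ll^mu\|_1+Ce^{-cl}|u|_{\alpha,s'}\;.
\end{equation}
The $w$ with $\int w=0$ and $|w|_{\alpha/4,s}\leq1$ form a compact subset of $L^1$.
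The continuous functions $(E,w)\mapsto\|\Ll_E^nw\|_1$ decrease to zero by
Lemma~\ref{lem-unique}. By Dini's theorem they are all below $1/(2C_1)$ for some
$n=n_0$. Therefore
$$
\|\Ll^{m+l+n_0}u\|_1\;\leq\;\tfrac12\,\|\Ll^mu\|_1+Ce^{-cl}|u|_{\alpha,s'}\;.
$$
Iterate this about $\sqrt n$ times with $l$ of order $\sqrt n$, and use
\eqref{eq-two} once more. \hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-crit}. We differentiate on a scale of
spaces, as in \cite{GL}. Let $\Bb_k$, $0\leq k\leq k_0$, be the space with norm
$|\cdot|_{4^{-k}\beta,s_k}$. Starting from $s_{k_0}=1$, choose $s_k$ so much larger
than $s_{k+1}$ that two properties hold. First, $E\mapsto\Ll_E$ is $C^{r+1}$ as a map
into the operators $\Bb_k\to\Bb_{k+1}$; this is possible by (H1). Second, on functions
of integral zero, $R_E=\sum_{n\geq0}\Ll_E^n$ is uniformly bounded from $\Bb_k$ to
$\Bb_{k+1}$; this is possible by Lemma~\ref{lem-rate}. The range of
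$\Ll_{E'}-\Ll_E$ consists of functions of integral zero, and
$$
R_{E'}-R_E\;=\;R_{E'}\,(\Ll_{E'}-\Ll_E)\,R_E\;.
$$
Thus $R_E$ is Lipschitz in $E$ at the cost of three steps in the scale. At the cost of
two more it is differentiable, with derivative $R_E(\partial_E\Ll_E)R_E$. By induction
it is $C^r$ at the cost of a number of steps depending only on $r$. With the constant
density $u=1/\pi$ one has $\rho_E=u+R_E(\Ll_Eu-u)$. So $E\mapsto\rho_E\in\Bb_{k_0}$ is
$C^r$ for a suitable $k_0=k_0(r)$.

As $\rho_E$ is bounded, $\int dx\,\rho_E(t,x)\log\|B_n(t)e_x\|$ differs from
$\log\|B_n(t)\|$ by a bounded amount. Invariance then gives
$\gamma(E)=\EE\int dx\,\rho_E(t,x)\log\|B^E(t)e_x\|$, which is $C^r$.
\hfill $\Box$

\section{Reduction to oscillatory integrals}
\label{sec-osc}

A matrix close to $\one$ acts on short arcs almost as a translation. This reduces
(H3) to a scalar estimate. We write $v\wedge w=\det(v,w)$, and subsets of a
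probability space carry the conditional measure.

\begin{proposi}
\label{prop-osc}
Let $\kappa_0>0$. Suppose that for all $E$, $i$ and all large $K$, the pasts and the
futures have finite partitions into sets $\Aa$ and $\Ff$ with the following
properties, with constants independent of $E,K,\Aa,\Ff$.

\vspace{.1cm}

\noindent {\rm (i)} On $\Aa\times\Ff$ one has $G(a,t)=g_1(t)\,h(a,t)\,g_2(a)$ with
$g_1,g_2$ bounded in ${\rm SL}(2,\RR)$ and $\|h-\one\|\leq CK^{-2/3}$.

\vspace{.1cm}

\noindent {\rm (ii)} For all $x$ and $K/\log K\leq|\xi|\leq K\log K$, the operator
$L^2(\Ff)\to L^2(\Aa)$ with kernel $\exp(\imath\xi\,e_x\wedge h(a,t)e_x)$ has norm at
most $CK^{-\kappa_0}$.

\vspace{.1cm}

\noindent Then {\rm (H3)} holds with $\kappa=\frac12\min\{\kappa_0,\frac16\}$.
\end{proposi}

\noindent {\bf Proof.} It suffices to show $\|\Uu^*P_K\|\leq CK^{-2\kappa}$, where
$(\Uu^*\varphi)(a)=\int d\nu_i(t)\,\varphi_t\circ G(a,t)$. By the Cauchy-Schwarz
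inequality one may treat each $\Aa\times\Ff$ separately. Composition with $g_2(a)$ is
bounded on $H^0$ and can be dropped. By non-stationary phase,
$\phi_t=(P_K\varphi_t)\circ g_1(t)$ has its frequencies in $K/C\leq|\xi|\leq CK$, up
to an error $\Oo(K^{-10})\|\varphi_t\|$ which we discard. We are left with the average
over $t\in\Ff$ of $\phi_t(x+\zeta(a,t,x))$, where $x+\zeta$ is the image of $x$ under
$h$. Here $\zeta$ and $\partial_x\zeta$ are $\Oo(K^{-2/3})$, and
$\zeta=e_x\wedge he_x+\Oo(K^{-4/3})$.

Divide $S^1_\pi$ into arcs of length about $K^{-1/2}$, with centers $x_j$. On the
$j$th arc replace $\zeta$ by $\zeta_j=e_{x_j}\wedge he_{x_j}$. This moves the argument
of $\phi_t$ by $\Oo(K^{-7/6})$. The total error in $H^0$ is therefore at most
$CK^{-7/6}\|\partial_x\phi_t\|\leq CK^{-1/6}\|\phi_t\|$. Let $\chi_j$ be a smooth
cut-off at scale $K^{-1/2}$ which equals $1$ on the $j$th arc and its neighbors. On
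that arc, $\phi_t(x+\zeta_j)=(\chi_j\phi_t)(x+\zeta_j)$. Up to an error
$\Oo(K^{-10})\|\phi_t\|$, the frequencies of $\chi_j\phi_t$ are in the range of (ii).
By Plancherel's theorem, the average over $t$ of $(\chi_j\phi_t)(x+\zeta_j)$ has norm
in $L^2(\Aa\times S^1_\pi)$ at most
$CK^{-\kappa_0}\|\chi_j\phi\|+CK^{-10}\|\phi\|$. Now sum the squares over $j$.
\hfill $\Box$

\vspace{.2cm}

In two of the applications the phase is a product. Call a real random variable $X$
{\em $c$-spread below $\delta_X$} if there are finite partitions $\Pp_\delta$,
$0<\delta\leq\delta_X$, finer for smaller $\delta$, such that on each atom of
$\Pp_\delta$ the oscillation of $X$ is at most $\delta$ and its variance is at least
$c\delta^2$. The next lemma is a version of the fractal uncertainty principle of
Dyatlov and Jin \cite{DJ}, and the proof follows their induction on scales.

\begin{lemma}
\label{lem-FUP}
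If $X(a)$ and $Y(t)$ are $c$-spread below $\delta_X$ and $\delta_Y$, then the operator
$\Kk$ with kernel $e^{\imath\xi X(a)Y(t)}$ has norm at most
$C(|\xi|\delta_X\delta_Y)^{-\kappa_1}$, where $C$ and $\kappa_1>0$ depend only on $c$.
\end{lemma}

\noindent {\bf Proof.} By scaling take $\xi=1$; we may assume
$\delta_X\delta_Y\geq1$. Let $\Pp_\delta$ and $\Qq_\delta$ be the partitions for $X$
and $Y$, and let $1\ll\vartheta\ll L$ be constants. For an atom $Q$, fix a value $y_Q$
of $Y$ on $Q$ and set $F_Q(x)=\EE(e^{\imath x(Y-y_Q)}\varphi\,|\,Q)$. For
$P\in\Pp_\delta$ let $\|F\|_{P,\delta}=\sup|F|+\vartheta\delta\sup|F'|$, with suprema
over the convex hull of $X(P)$. Let $\Xi(\delta)$ be the mean of
$\|F_{Q'}\|^2_{P,\delta}$ over $P\in\Pp_\delta$ and $Q'\in\Qq_{1/(L\delta)}$. Then
$\|\Kk\varphi\|^2\leq\Xi(\delta)\leq4\|\varphi\|^2$. It suffices to prove
$\Xi(\delta/L)\leq(1-c')\,\Xi(\delta)$ for $1/\delta_Y\leq\delta\leq\delta_X$, and to
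iterate.

Fix $P\in\Pp_\delta$ and $Q\in\Qq_{1/\delta}$. Let $M^2$ be the mean of
$\|F_{Q'}\|^2_{P,\delta}$ over the atoms $Q'\subset Q$ of $\Qq_{1/(L\delta)}$. The
function $F_Q$ is the mean of $e^{\imath x(y_{Q'}-y_Q)}F_{Q'}(x)$, so
$|F_Q'|\leq M/\delta$ on the hull of $X(P)$. On each atom $P'\subset P$ of
$\Pp_{\delta/L}$ it follows that
$$
\|F_Q\|_{P',\delta/L}\;\leq\;|F_Q(X)|+(1+\vartheta)M/L\;.
$$
Fix $x_0\in X(P)$. Replace $F_{Q'}(X)$ by $F_{Q'}(x_0)$, and $(X-x_0)y_{Q'}$ by
$(X-x_0)Y$. This yields a function $\tilde\varphi$ of norm at most $M$ in $L^2(Q)$
with
$$
|F_Q(X)|\;\leq\;
\bigl|\EE\bigl(e^{\imath(X-x_0)(Y-y_Q)}\tilde\varphi\,\big|\,Q\bigr)\bigr|
+M/\vartheta+M/L\;.
$$
Let $\Kk_0:L^2(Q)\to L^2(P)$ be the operator appearing here, and $X',Y'$ independent
copies of $X,Y$ on $P$ and $Q$. Since $|(X-X')(Y-Y')|\leq1$,
$$
\|\Kk_0\|^4\;\leq\;{\rm Tr}\,(\Kk_0^*\Kk_0)^2\;=\;
\EE\cos\bigl((X-X')(Y-Y')\bigr)\;\leq\;1-\tfrac43\,c^2\;.
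$$
For suitable $\vartheta$ and $L$, the mean of $\|F_Q\|^2_{P',\delta/L}$ over
$P'\subset P$ is therefore at most $(1-c')M^2$. Now average over $P$ and $Q$.
\hfill $\Box$

\vspace{.2cm}

We shall check the hypothesis as follows. Let $X$ be a continuous function of a
sequence of independent symbols, and $\delta(w)$ its oscillation on the cylinder of a
word $w$. Suppose that for all $w$ and all extensions $w'$ of $w$ by one letter,
\begin{equation}
\label{eq-digit}
{\rm Var}(X\,|\,w)\;\geq\;c\,\delta(w)^2\;,\qquad\delta(w')\;\geq\;c\,\delta(w)\;>\;0\;.
\end{equation}
Stopping at the first word with $\delta(w)\leq\delta$ shows that $X$ is $c^3$-spread
below its total oscillation.

\section{Weak coupling and free solutions}
\label{sec-weak}

Let us collect what the three applications have in common. Enlarge $I$ slightly, and
let $J$ consist of its points within $2\lambda\|V\|_\infty$ of the spectrum at
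$\lambda=0$. Only these energies matter, because off the spectrum $N_\lambda$ is
locally constant and the exponents are real analytic.

The powers of $\left(\begin{smallmatrix}y&-1\\1&0\end{smallmatrix}\right)$ grow at
most linearly, uniformly in $|y|\leq2$. Given $\epsilon>0$, choose $n_0$ such that the
$n_0$th powers have norm at most $\frac12e^{\epsilon n_0}$. By continuity, every
product of $n$ real or complex matrices sufficiently close to one such matrix has norm
at most $C_\epsilon e^{\epsilon n}$. This gives (H2) with any prescribed $\epsilon$
once $\lambda$ is small.

We shall verify (H1) and (H3) with $\beta$ and $\kappa$ {\em independent of
$\lambda$}. Theorem~\ref{theo-crit} then shows that the left side of
\eqref{eq-Thouless} is $C^{r+1}$ on $J$ for small $\lambda$. Its derivative is a
multiple of the Hilbert transform of $dN_\lambda$. The Hilbert transform is its own
inverse up to sign, is bounded on Sobolev spaces, and has a kernel which is smooth off
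the diagonal. So $N_\lambda$ is locally in $H^{r+1}\subset C^r$ in the interior of $J$,
as required.

In the remaining sections $\epsilon$ is a sufficiently small fixed number. Constants
are uniform in $E\in J$, in $x$ and in small $\lambda$, unless written $C_\lambda$.

\vspace{.2cm}

A {\em free solution} is a non-zero real solution of
$\chi_{j+1}+\chi_{j-1}=y\chi_j$. Let $y=E=2\cos k\in[-2,2]\setminus\Ee_f$. Put $z=1$
if $D_f(0)>0$ and $z=e^{2\imath k}$ otherwise. In both cases
\begin{equation}
\label{eq-z}
D_f(\arg z)\;>\;0\;.
\end{equation}

\begin{lemma}
\label{lem-free}
Let $\chi$ be a free solution at such an energy and $r_m=\chi_m^2+\chi_{m+1}^2$. Then
$\inf r_m>0$, and $\limsup_mr_{m+n}/r_m$ is bounded uniformly in $n$. Along a sequence
$m\to\infty$, the shifts $(\chi_{m+j}/\sqrt{r_m})_j$ converge to a bounded free
solution $\phi$. The sequence $(z^j)_j$ is a constant multiple of the limit of
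$\frac1n\sum_{l<n}z^{-l}(\phi_{j+l}^2)_j$.
\end{lemma}

\noindent {\bf Proof.} For $E=\pm2$ one has $\chi_j=(\pm1)^j(b+b'j)$. Then $\phi_j^2$
is constant, and $z=1$. For $|E|<2$, $r_m$ is bounded above and below, and
$\phi_j^2=b\,(1+\cos(2kj+b'))$ with $b>0$. If $z\neq1$, then $E\neq0$ and so
$z^2\neq1$. The claim follows. \hfill $\Box$

\section{Application to expanding circle maps}
\label{sec-circle}

Here $\Omega$ is the full shift on $d$ digits, and $\theta(t)\in[0,1]$ is the number
with digits $t$. We take $B(t)=\Tt(\theta(t))$, where
$$
\Tt(\theta)=\begin{pmatrix}E-\lambda f(\theta)&-1\\1&0\end{pmatrix}\;,\qquad
(\partial_\theta\Tt)\,\Tt^{-1}=-\lambda f'\,Z\;,\qquad
Z=\begin{pmatrix}0&1\\0&0\end{pmatrix}\;.
$$
Then (H1) holds with $\beta=\log d$. A past $a$ selects a backward orbit
$\theta_1,\theta_2,\ldots$ of $\theta=\theta(t)$, with
$\partial_\theta\theta_j=d^{-j}$. Set $\Pi_j=\Tt(\theta_1)\cdots\Tt(\theta_j)$.
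Differentiating $G^n_a$ shows that $\partial_\theta G_a=\Gamma_aG_a$, where
\begin{equation}
\label{eq-Gamma}
\Gamma_a(\theta)\;=\;-\lambda\sum_{j\geq1}d^{-j}f'(\theta_j)\;\Pi_{j-1}Z\,\Pi_{j-1}^{-1}\;.
\end{equation}
By (H2), $\Gamma_a$ and $\partial_\theta\Gamma_a$ are bounded. Let $\psi$ solve the
eigenvalue equation with $(\psi_0,\psi_{-1})=e_x$, so that
$v_j=\Pi_j^{-1}e_x=(\psi_{-j},\psi_{-j-1})$. Then
\begin{equation}
\label{eq-X}
e_x\wedge\Gamma_ae_x\;=\;\lambda\,X_{\theta,x}(a)\;,\qquad
X_{\theta,x}(a)\;=\;\sum_{j\geq1}d^{-j}f'(\theta_j)\,\psi_{-j}^2\;.
\end{equation}

\begin{lemma}
\label{lem-circle}
For small $\lambda$, the variance of $X_{\theta,x}$ is bounded below by a positive
constant, uniformly in $\theta$.
\end{lemma}

\noindent {\bf Proof.} Suppose not, and pass to a limit $\lambda\to0$ along which
$\theta$, $x$ and $E$ converge. For each $p\in\ZZ$, the points $(\theta+p)d^{-j}$ form
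a backward orbit. So there is a free solution $\chi$, at an energy in
$[-2,2]\setminus\Ee_f$, for which
$$
W_\chi(\sigma)\;=\;\sum_{j\geq1}d^{-j}\chi_j^2\,f'(d^{-j}\sigma)
$$
is constant on $\theta+\ZZ$. The first $m$ terms are $d^m$-periodic. Hence
$W_{\chi_{m+\cdot}}(\sigma+1)=W_{\chi_{m+\cdot}}(\sigma)$ for all
$\sigma\in d^{-m}(\theta+\ZZ)$. Let $m\to\infty$ as in Lemma~\ref{lem-free}. Then
$W_\phi$ is $1$-periodic on $\RR$, and the same holds for all shifts of $\phi$.
Therefore $W(\sigma)=\sum_{j\geq1}d^{-j}z^jf'(d^{-j}\sigma)$ is $1$-periodic. It
satisfies $d\,W(d\,\sigma)=z(f'(\sigma)+W(\sigma))$, so it has mean zero. Its periodic
primitive $F$ of mean zero obeys $f=z^{-1}F\circ T-F$. The sums
$\sum_{j<n}z^{-j}f\circ T^j$ are then bounded, which contradicts \eqref{eq-z}.
\hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-hyp} for circle maps. On the cylinder of a
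word of length $n$, $X_{\theta,x}$ equals a constant plus
$d^{-n}\|v_n\|^2X_{\theta_n,x_n}$, where $x_n$ is the direction of $v_n$. The functions
$X_{\theta,x}$ are uniformly bounded, so Lemma~\ref{lem-circle} implies
\eqref{eq-digit}.

In Proposition~\ref{prop-osc} let $\Aa$ be the set of all pasts. Let the $\Ff$ be
cylinders on which $\theta$ runs through an interval $[\theta',\theta'+\varrho]$, with
$\varrho$ of order $K^{-3/4}$ and $\theta'=\theta(t')$. Then $G(a,t)=h\,G(a,t')$ with
$h=G_a(t,t')=\one+\Oo(\varrho)$, and
$$
e_x\wedge he_x\;=\;\lambda\,(\theta-\theta')\,X_{\theta',x}(a)+\Oo(\varrho^2)\;.
$$
The variable $\theta-\theta'$ also satisfies \eqref{eq-digit}. By
Lemma~\ref{lem-FUP}, the norm in (ii) is at most
$C(\lambda|\xi|\varrho)^{-\kappa_1}+C|\xi|\varrho^2$. This is bounded by
$C_\lambda K^{-\kappa_0}$ with $\kappa_0$ independent of $\lambda$, which proves (H3).
\hfill $\Box$

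\section{Application to cat maps}
\label{sec-cat}

Let $Te_u=\Lambda e_u$ and $Te_s=\Lambda^{-1}e_s$ with $\Lambda>1$, and let
$\partial_u,\partial_s$ be the derivatives in these directions. Let $\Tt(\theta)$ be as
above and $\Tt_n(\theta)=\Tt(T^{n-1}\theta)\cdots\Tt(\theta)$. For points on a common
unstable, respectively stable, line, the holonomies from $\theta'$ to $\theta$ are
$$
H^u(\theta,\theta')=\lim_{n}\Tt_n(T^{-n}\theta)\Tt_n(T^{-n}\theta')^{-1}\;,\qquad
H^s(\theta,\theta')=\lim_{n}\Tt_n(\theta)^{-1}\Tt_n(\theta')\;.
$$
They solve $\partial_uH^u=\Gamma^uH^u$ and $\partial_sH^s=\Gamma^sH^s$. Here
$\Gamma^u(\theta)$ is the series \eqref{eq-Gamma} with $d$, $f'$, $\theta_j$ replaced
by $\Lambda$, $\partial_uf$, $T^{-j}\theta$. Its $j$th term and the
$\partial_u$-derivative of that term have size $\Oo(\Lambda^{-j}e^{C\epsilon j})$ and
Lipschitz constant $\Oo(e^{C\epsilon j})$. So $\Gamma^u$ and $\partial_u\Gamma^u$ are
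$\frac12$-H\"older on the torus. By reversing time, so are $\Gamma^s$ and
$\partial_s\Gamma^s$. These bounds persist for complex $E$ near $J$.

We code $T$ by a generating Markov partition into parallelograms with sides along
$e_s$ and $e_u$ \cite{AW}. The Lebesgue measure becomes a mixing Markov measure. Within
a parallelogram, the stable coordinate of the point $\theta(\omega)$ is a function of
the past, the unstable coordinate is a function of the future, and both are uniformly
distributed. Let $\Theta(\omega)$ be the stable holonomy from $\theta(\omega)$ to a
fixed unstable side of its parallelogram. Since $H^s$ commutes with the cocycle,
$$
B\;=\;\Theta(S\omega)\,\Tt(\theta(\omega))\,\Theta(\omega)^{-1}
$$
depends only on the future. It has Lyapunov exponent $\gamma_\lambda$ and satisfies
(H2). By Cauchy's estimates it satisfies (H1) with $\beta=\frac12\log\Lambda$. The
H\"older continuity of $\Theta$ also gives
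\begin{equation}
\label{eq-Gcat}
G_a(t,t')\;=\;\Theta(a,t)\;H^u(\theta(a,t),\theta(a,t'))\;\Theta(a,t')^{-1}\;.
\end{equation}

Cut the sides of the parallelograms into intervals of length between $\varrho/2$ and
$\varrho=K^{-9/20}$. This defines the sets $\Aa$ and $\Ff$. Write the points of one
small box as $\theta_{p,q}=\theta_{0,0}+pe_s+qe_u$ with $p,q\geq0$, and put
$$
U_{p,q}=H^u(\theta_{p,q},\theta_{p,0})\;,\qquad
\tilde U_{p,q}=H^s(\theta_{p,q},\theta_{0,q})\;.
$$
By \eqref{eq-Gcat}, $G(a,t)$ factorizes as in Proposition~\ref{prop-osc}, with the loop
$h=U_{0,q}^{-1}\,\tilde U_{p,q}^{-1}\,U_{p,q}\,\tilde U_{p,0}$. Since
$\partial_q^2U_{p,q}$ is $\frac12$-H\"older, Taylor's formula gives
$$
U_{p,q}\;=\;U_{0,q}+q\,\bigl(\Gamma^u(\theta_{p,0})-\Gamma^u(\theta_{0,0})\bigr)
+\Oo(\varrho^{5/2})\;,
$$
and similarly for $\tilde U$. Consequently, up to an error $\Oo(\varrho^{5/2})$,
$$
h-\one\;=\;q\bigl(\Gamma^u(\theta_{p,0})-\Gamma^u(\theta_{0,0})\bigr)
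-p\bigl(\Gamma^s(\theta_{0,q})-\Gamma^s(\theta_{0,0})\bigr)
+pq\,[\Gamma^u,\Gamma^s](\theta_{0,0})\;.
$$
Thus $\|h-\one\|\leq C\varrho^{3/2}\leq CK^{-2/3}$, and for some function $b$
\begin{equation}
\label{eq-phasecat}
e_x\wedge he_x\;=\;\lambda\,q\,\bigl(W(p)-W(0)\bigr)+p\,b(q)+\Oo(\varrho^{5/2})\;.
\end{equation}
Here, as in \eqref{eq-X},
$$
W(p)\;=\;\sum_{j\geq1}\Lambda^{-j}\,(\partial_uf)(T^{-j}\theta_{p,0})\;\psi_{-j}(p)^2\;,
\qquad p\in\RR\;,
$$
where $\psi(p)$ is the solution along the orbit of $\theta_{p,0}$ with initial
condition $e_x$. The term $p\,b(q)$ is as large as the first one, but it is linear in
$p$. We shall remove it by taking second differences in $p$. For this we need that $W$
is far from affine at all scales.

\begin{lemma}
\label{lem-rough}
Let $\chi$ be a free solution at an energy in $[-2,2]\setminus\Ee_f$ and let $\theta$
be any point. Then the function
$W_\chi(\sigma)=\sum_{j\geq1}\Lambda^{-j}\chi_j^2\,(\partial_uf)(T^{-j}(\theta+\sigma e_s))$
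is not Lipschitz on any interval.
\end{lemma}

\noindent {\bf Proof.} Let $g=\partial_s\partial_uf$. The $j$th term has derivative
$\chi_j^2\,g(T^{-j}(\theta+\sigma e_s))$ and second derivative
$\Oo(\Lambda^j\chi_j^2)$. Suppose $W_\chi$ is Lipschitz on an interval. A difference
quotient with step $\Lambda^{-n}$ shows that, on a smaller interval and for large $n$,
$$
\Bigl|\sum_{j=1}^n\chi_j^2\,g(T^{-j}(\theta+\sigma e_s))\Bigr|
\;\leq\;C+C\sum_{j\geq1}\Lambda^{-|j-n|}\chi_j^2\;\leq\;C\,r_n\;.
$$
Subtract the sums up to $m+n$ and up to $m$, and divide by $r_m$. The images of a stable
segment under $T^{-m}$ become dense as $m\to\infty$. Lemma~\ref{lem-free} therefore
gives $|\sum_{j=1}^n\phi_j^2\,g\circ T^{-j}|\leq C$ on the whole torus, for all $n$. By
subtraction this holds, with $2C$, for all shifts of $\phi$. So
$\sum_{j=1}^nz^jg\circ T^{-j}$ is bounded, and $D_g(\arg z)=0$.

In terms of Fourier coefficients,
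$D_g(k)=\sum|\sum_{j\in\ZZ}e^{\imath kj}\,\hat g((T^t)^jm)|^2$, where the outer sum runs
over the orbits of $T^t$ in $\ZZ^2\setminus\{0\}$. One has
$\hat g(m)=-4\pi^2(m\cdot e_s)(m\cdot e_u)\hat f(m)$, and this multiplier is non-zero and
constant on each orbit. Hence $D_f(\arg z)=0$, which contradicts \eqref{eq-z}.
\hfill $\Box$

\vspace{.2cm}

Set $p_4=p_1+p_2-p_3$ and $F(p_1,p_2,p_3)=W(p_1)+W(p_2)-W(p_3)-W(p_4)$.

\begin{lemma}
\label{lem-porous}
There is $c>0$ such that, for small $\lambda$ and any $\theta_{0,0}$, every cube of side
$\ell\leq1$ contains a cube of side $c\ell$ on which $|F|\geq c\,\ell^{41/40}$.
\end{lemma}

\noindent {\bf Proof.} It suffices to treat $\ell=\Lambda^{-n}$. We first rescale $W$
around a point $p$. With $v_j=(\psi_{-j},\psi_{-j-1})$, consider for $|\sigma|\leq2$
$$
w(\sigma)\;=\;\Lambda^n\,\|v_n(p)\|^{-2}\;W(p+\Lambda^{-n}\sigma)\;.
$$
The $l$th $\sigma$-derivative of the transfer matrix at site $-j$ is
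$\Oo(\lambda\Lambda^{l(j-n)})$, for $l=1,2$. Differentiating the product and using (H2),
one finds $\partial_\sigma v_j=M_jv_j$ with $M_j=\Oo(\lambda\Lambda^{j-n})$ and
$\partial_\sigma M_j=\Oo(\lambda\Lambda^{2(j-n)})$. For $j\leq n$, the $j$th term of $w$
therefore has second derivative $\Oo(\Lambda^{j-n}e^{2\epsilon(n-j)})$. The sum of these
terms is thus an affine function plus a function bounded in $C^2$. For $j>n$, the $j$th
term is $\Oo(\Lambda^{n-j}e^{2\epsilon(j-n)})$. Moreover, $v_n/\|v_n(p)\|$ is constant in
$\sigma$ up to $\Oo(\lambda)$. So along any sequence with $\lambda\to0$, after
subtracting affine functions, a subsequence of the $w$ converges uniformly. The limit is
the sum of a Lipschitz function and some $W_\chi$. By Lemma~\ref{lem-rough} it is not
affine on any interval.

Now rescale the cube to $[0,1]^3$. Let $R$ be the largest of the four numbers
$\|v_n(p_k)\|^2$ at its corner. Then $R\geq ce^{-2\epsilon n}\geq c\,\ell^{1/40}$, and
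$$
\Lambda^nR^{-1}F\;=\;\mbox{affine function}\;+\;\sum_{k=1}^4b_k\,w_k(\sigma_k)\;,
\qquad\max_k|b_k|=1\;,
$$
where $\sigma_4=\sigma_1+\sigma_2-\sigma_3$ and the $w_k$ are as above, with their affine
parts removed. If the lemma failed, there would be a sequence with $\lambda\to0$ along
which this function tends to zero on increasingly dense subsets of $[0,1]^3$. The affine
functions then stay bounded, and a subsequence converges uniformly to zero. In the limit
take $k$ with $|b_k|=1$. The three other variables are local coordinates, and $\sigma_k$
is a signed sum of them. A mixed second difference in two of these coordinates
annihilates all terms except $w_k$. So the limit of $w_k$ is affine on an interval, a
contradiction. \hfill $\Box$

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-hyp} for cat maps. Fix an integer
$L\geq2/c$ and divide $[0,\varrho]^3$ into $L^3$ equal cubes. Discard one that lies in
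the cube given by Lemma~\ref{lem-porous}, and repeat in the others until the side reaches
$\varrho^{21/20}$. For small $\varrho$, one has $|F|>\varrho^{11/10}$ on all discarded
cubes. Hence the set $\{|F|\leq\varrho^{11/10}\}$ has relative measure at most
$C\varrho^{c'}$, with $c'>0$ independent of $\lambda$.

Let $\Kk$ have the kernel $\exp(\imath\xi(\lambda qW(p)+p\,b(q)))$. Bounding
$\|\Kk\|^4$ by the trace of $(\Kk^*\Kk)^2$ and using Jensen's inequality,
$$
\|\Kk\|^8\;\leq\;\EE_{q,q'}\,
\Bigl|\EE_p\,e^{\imath\xi\lambda(q-q')W(p)}\,e^{\imath\xi p(b(q)-b(q'))}\Bigr|^4\;.
$$
For $\varphi$ supported in $[0,\varrho]$ and any real $y$, the Cauchy-Schwarz inequality
gives
$$
\Bigl|\int dp\;\varphi(p)e^{\imath yp}\Bigr|^4\;\leq\;2\varrho\,\|\varphi*\varphi\|_2^2
\;=\;2\varrho\int dp_1dp_2dp_3\;
\varphi(p_1)\varphi(p_2)\overline{\varphi(p_3)\varphi(p_4)}\;.
$$
This eliminates $b$. Averaging over $q$ and $q'$, we get
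$$
\|\Kk\|^8\;\leq\;\frac{C}{\varrho^3}\int_{[0,\varrho]^3}
\min\bigl\{1,|\lambda\xi\varrho F|^{-2}\bigr\}
\;\leq\;C\varrho^{c'}+C\,\bigl|\lambda\xi\varrho^{21/10}\bigr|^{-2}\;.
$$
Here $K\varrho^{21/10}=K^{11/200}$. The term with $W(0)$ in \eqref{eq-phasecat} does not
affect the norm, and the error term changes it by $\Oo(K^{-1/8}\log K)$. So
Proposition~\ref{prop-osc} applies with $\kappa_0$ independent of $\lambda$.
\hfill $\Box$

\section{Application to Bernoulli potentials}
\label{sec-Bernoulli}

For the chain and the ladder, $\Omega$ is the full shift of the potentials $V_n$; for the
ladder $V_n$ is a diagonal $2\times2$ matrix. The eigenvalue equation is a recursion in
$\RR^4$ for $\Psi_n=(\psi_{n+1},\ldots,\psi_{n-2})$, respectively
$\Psi_n=(\psi_n,\psi_{n-1})$, whose $n$th step depends only on $V_n$. Green's formula
provides a symplectic form $\Ww$ on $\RR^4$, the Wronskian. If $\psi$ and $\varphi$ are
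solutions for the potentials $V'$ and $V$, then
\begin{equation}
\label{eq-Green}
\Ww(\Psi_{n+1},\Phi_{n+1})-\Ww(\Psi_n,\Phi_n)\;=\;
c_0\,\lambda\,\langle\psi_n,(V_n-V_n')\varphi_n\rangle\;,
\end{equation}
with a normalization constant $c_0\neq0$. In particular the transfer matrices preserve
$\Ww$. Orthogonality below refers to $\Ww$.

At $\lambda=0$ the solutions are spanned by $\chi_n{\bf e}_1$ and $\chi'_n{\bf e}_2$,
where $\chi,\chi'$ are free solutions with parameters $y_1,y_2$. For the chain,
${\bf e}_1={\bf e}_2=1$, and $y_1,y_2$ are the roots of $y+\tau(y^2-2)=E$, with sum
$-1/\tau$. For the ladder and $E>1$, one has ${\bf e}_{1,2}=(1,\pm1)$ and
$y_{1,2}=E\mp1$; for $E<-1$ the indices are exchanged. In all cases $y_1$ is within
$\Oo(\lambda)$ of $[-2,2]$ for $E\in J$, while $|y_2|\geq2+c$. Thus
$\RR^4=P_0\oplus\RR e_u\oplus\RR e_s$. Here $P_0$ is the plane of the open channel $y_1$,
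and $e_u,e_s$ belong to the solutions $\Lambda^{\pm n}{\bf e}_2$, with $\Lambda$ real and
$|\Lambda|\geq1+c$. Comparing growth rates shows that $e_u$ and $e_s$ are orthogonal to
$P_0$. We choose $c_0$ so that $\Ww$ is the form $\wedge$ on $P_0$, in the coordinates
$(\chi_0,\chi_{-1})$.

For small $\lambda$, the projective action near $e_u$ contracts $m$ steps by
$\Oo(|\Lambda|^{-m}e^{\epsilon m})$, and so does the inverse action near $e_s$. This gives
invariant lines, spanned by vectors $\uu(a)=e_u+\Oo(\lambda)$ depending only on the past
and $\sv(t)=e_s+\Oo(\lambda)$ depending only on the future. We normalize their $e_u$ and
$e_s$ components to $1$. They vary by $\Oo(\lambda|\Lambda|^{-m}e^{\epsilon m})$ on
cylinders of length $m$, and they extend holomorphically to complex $E$ near $J$ with the
same bounds. The plane $P(a,t)=\{\uu(a),\sv(t)\}^\perp$ is invariant.

Identify $P(a,t)$ with $\sv(t)^\perp/\RR\sv(t)$, and the latter with $P_0=\RR^2$ by
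projecting $P_0$ along $e_u$ into $\sv(t)^\perp$. Both maps preserve $\Ww$. The induced
cocycle $B(t)\in{\rm SL}(2,\RR)$ depends only on the future and is $\Oo(\lambda)$-close to
the free matrix with $y=y_1$. It satisfies (H1), with $\beta$ independent of $\lambda$, and
(H2). The top exponent $\gamma_1$ is the mean logarithmic expansion along $\uu$, which is
analytic in $E$. The second exponent $\gamma_2$ is that of $B$. The Thouless formula for
block Jacobi matrices \cite{CrS,ChS} states that $\gamma_1+\gamma_2$ is a positive multiple
of the integral in \eqref{eq-Thouless} plus a constant. In particular the sum is analytic
off the spectrum, and there $\gamma_1$ is analytic wherever $|y_1|\neq|y_2|$, by the same
contraction argument.\footnote{For the chain, $y_1$ and $y_2$ collide at an energy outside
the spectrum. Away from a neighborhood of the spectrum, the assertion of
Theorem~\ref{theo-Bernoulli} on the exponents of the chain therefore refers to their sum.}
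By Section~\ref{sec-weak} only (H3) remains.

\vspace{.2cm}

\noindent {\bf Proof} of Theorem~\ref{theo-Bernoulli}. Our identification of $P(a',t)$ with
$P(a,t)$ is the projection along $\sv(t)$. The holonomy $G_a(t,t')$ is the projection of
$P(a,t')$ onto $P(a,t)$ along $\uu(a)$. Indeed, this projection commutes with the dynamics,
and at time $-n$ it is $\one+\Oo(e^{-\beta n})$.

Let $\Aa$ and $\Ff$ be cylinders of length $m$, with $|\Lambda|^{-m}$ of order $K^{-9/20}$.
We may assume $e^{\epsilon m}\leq K^{1/100}$, and we set
$\varrho=|\Lambda|^{-m}e^{\epsilon m}$. Pick $a^0\in\Aa$ and $t^0\in\Ff$. Then
$$
G(a,t)=G_{a^0}(t,t^0)\;h\;G(a,t^0)\;,\qquad h=G_{a^0}(t,t^0)^{-1}G_a(t,t^0)\;.
$$
Let $\uu_0=\uu(a^0)$, and let $\sv_0$ be the multiple of $\sv(t^0)$ with
$\Ww(\uu_0,\sv_0)=1$. Up to scalar factors,
$$
\uu(a)=\uu_0+{\bf p}+\Oo(\varrho)\,\sv_0\;,\qquad
\sv(t)=\sv_0+{\bf q}+\Oo(\varrho)\,\uu_0\;,
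$$
with ${\bf p},{\bf q}\in P(a^0,t^0)$ of size $\Oo(\varrho)$. The loop $h$ moves a vector
$v\in P(a^0,t^0)$ along $\sv_0$ into $\uu(a)^\perp$, then along $\uu(a)$ into
$\sv(t)^\perp$, along $\sv(t)$ into $\uu_0^\perp$, and finally along $\uu_0$ into
$\sv_0^\perp$. Up to $\Oo(\varrho^2)$, the coefficients of the first three moves are
$-\Ww({\bf p},v)$, $\Ww({\bf q},v)$ and $\Ww({\bf p},v)$. Hence
$$
hv\;=\;v+\Ww({\bf q},v)\,{\bf p}+\Ww({\bf p},v)\,{\bf q}+\Oo(\varrho^3)\;.
$$
So $\|h-\one\|\leq C\varrho^2\leq CK^{-2/3}$. If $v$ corresponds to $e_x$, then
$$
e_x\wedge he_x=-2X(a)Y(t)+\Oo(\varrho^3)\;,\qquad
X(a)=\frac{\Ww(v,\uu(a))}{\Ww(\uu(a),\sv_0)}\;,\quad
Y(t)=\frac{\Ww(v,\sv(t))}{\Ww(\uu_0,\sv(t))}\;.
$$

Let us check \eqref{eq-digit} for $X$. Take a cylinder of length $n\geq m$ in $\Aa$ and two
pasts $a,a'$ in it, with $a'$ fixed. The vector $v'=v+X(a')\sv_0$ lies in $P(a',t^0)$. Let
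$\tilde v$ be its transport back to time $-n$. Let $\tilde a$ be the part of $a$ before time
$-n$, and $d_n(a)$ the expansion factor along $\uu$ from time $-n$ to time $0$. Then
$$
X(a)-X(a')\;=\;\frac{\Ww(v',\uu(a))}{\Ww(\uu(a),\sv_0)}
\;=\;\frac{\Ww(\tilde v,\uu(\tilde a))}{d_n(a)\,\Ww(\uu(a),\sv_0)}\;.
$$
By the H\"older bound on $\uu$, the denominator varies on the cylinder by a factor
$1+\Oo(\lambda)$. In the numerator, continue $\tilde v$ to the left with the potential of
$a'$, and $\uu(\tilde a)$ with that of $a$. After $j$ steps the first solution has grown by
at most $Ce^{\epsilon j}$, and the second is $\Oo(|\Lambda|^{-j}e^{\epsilon j})$. Summing
\eqref{eq-Green} gives, uniformly as $\lambda\to0$,
$$
\Ww(\tilde v,\uu(\tilde a))\;=\;c_0\lambda\,\|\tilde v\|\,
\Bigl(\,\sum_{j\geq1}\Lambda^{-j}\chi_{-j}\bigl(\eta_{-n-j}(a)-\eta_{-n-j}(a')\bigr)
+o(1)\Bigr)\;.
$$
Here $\eta_l=\langle{\bf e}_1,V_l\,{\bf e}_2\rangle$, and $\chi$ is a free solution with
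initial data of size about $1$ which does not depend on $a$. The $\eta_l$ are independent
and non-constant, and $\chi_{-1}^2+\chi_{-2}^2\geq c$. So the oscillation and the standard
deviation of $X$ on the cylinder are both comparable to
$\lambda\|\tilde v\|/|d_n(a')|$. For fixed $a'$ this quantity changes by a bounded factor
when $n$ increases by $1$. As $a'$ is arbitrary, \eqref{eq-digit} follows. Taking $n=m$ shows
that $X$ is spread below $\delta_X\geq c\lambda|\Lambda|^{-m}e^{-2\epsilon m}$.

The same argument with time reversed applies to $Y$. Thus
$K\delta_X\delta_Y\geq c\lambda^2K^{3/50}$, while $K\varrho^3\leq CK^{-3/10}$. By
Lemma~\ref{lem-FUP}, Proposition~\ref{prop-osc} applies with $\kappa_0$ independent of
$\lambda$. This proves (H3). \hfill $\Box$

\end{document}
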